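# A converse to Hawking's area theorem for Kerr black holes in vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Einstein vacuum equations allow one Kerr black hole to turn into another, in finite advanced time, if and only if the horizon area increases. Either black hole may be extremal, and the solutions are smooth. Consequently every Kerr black hole forms from smooth vacuum data on $\mathbb R^3$ without trapped surfaces. A Schwarzschild black hole of mass $M$ can become an extremal Kerr black hole of any mass above $\sqrt2M$, and an extremal one can become a Schwarzschild black hole of any mass above $M/\sqrt2$. The proof transplants the collar construction of Mantoulidis–Schoen and Li–Mantoulidis to the event horizon.

## 1. Introduction

The Kerr solution $\mathrm{Kerr}(M,a)$, with $M>0$ and $|a|\le M$, has horizon radius $r_+=M+\sqrt{M^2-a^2}$ and horizon area
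$$\mathcal A(M,a)=8\pi Mr_+ .$$
Hawking [H] proved that horizon area cannot decrease. Christodoulou [Ch1] showed, for the capture of test particles, that changes of $(M,a)$ can approach this limit. We ask whether the area law is the only restriction in the nonlinear vacuum theory. This includes the problem, raised by Kehle and Unger [KU2], of finding a vacuum mechanism that can both spin up and spin down a Kerr black hole.

### Previous results

- Li and Mei [LMe] constructed smooth vacuum data collapsing to slowly rotating Kerr black holes.
- Kehle and Unger disproved the third law of black hole mechanics with charged matter [KU1]. In vacuum they formed Kerr black holes with prescribed $M$ and $|a|\ll M$ from $H^{7/2-}$ data [KU2], building on the characteristic gluing of [ACR, CR].
- Crump, Gadioux, Reall and Santos [CGRS] found third-law violations numerically in five-dimensional vacuum.
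- Czimek [Cz] glued any Boyer–Lindquist sphere in a Kerr exterior to an extremal Kerr horizon of sufficiently large mass. He deduced that the third law fails in vacuum, for $H^{7/2-}$ data. Subextremal targets are not treated there.

To our knowledge, no earlier vacuum construction reaches all spins, lowers the mass, or identifies the threshold for a transition.

### Results

Let $S$ be a spacelike sphere in a spacetime with metric $\mathbf g$. Let $L,\underline L$ be its outgoing and ingoing future null normals, with $\mathbf g(L,\underline L)=-1$. Write $\theta,\underline\theta$ for their expansions, $g$ for the induced metric, $K$ for its Gauss curvature, and $\omega(X)=-\mathbf g(\nabla_XL,\underline L)$.

We call $S$ **untrapped** if $\theta>0>\underline\theta$. We call it **stable** if, for some choice of $L$,
$$Q(g,\omega):=K-\operatorname{div}\omega-|\omega|^2>0 .$$

On Kerr we use ingoing coordinates $(t,r,\vartheta,\phi)$, where $t$ is advanced time minus $r$. The slices of constant $t$ are spacelike and cross the future horizon. *Coordinate spheres* have constant $t$ and $r$.

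Let $D$ be a smooth vacuum initial data set with outer boundary a sphere $S$. We assume that the data extend as vacuum data slightly past $S$.

**Definition.** An **$(M,a)$-completion** of $D$ is a smooth vacuum initial data set $\Sigma=D\cup_S([0,\infty)\times S^2)$ with three properties.

(a) The spheres $\{s\}\times S^2$, $s>0$, are untrapped.

(b) For large $s$, $\Sigma$ is a slice $\{t=t_0\}$ of $\mathrm{Kerr}(M,a)$. This identification extends to an isometric embedding of a neighbourhood of $\{t\ge t_0,\ r\ge r_+\}$ into the maximal development of $\Sigma$.

(c) The horizon $\{r=r_+\}$ continues to the past as a smooth null hypersurface $\mathcal H$ until it meets $\Sigma$, in a sphere $S_*\subset\Sigma\setminus D$ enclosing $S$.

Thus $\mathcal H$ is the event horizon, and after finite advanced time the horizon and the exterior are exactly Kerr. Condition (a) prevents $D$ from being hidden behind another apparent horizon or a neck.

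**Theorem 1.** *Let $|a_1|\le M_1$ and $|a_2|\le M_2$. Let $D=\{t=0,\ r_0<r\le r_+\}\subset\mathrm{Kerr}(M_1,a_1)$, where $0<r_0<r_+$. Then $D$ has an $(M_2,a_2)$-completion if and only if*
$$\mathcal A(M_1,a_1)<\mathcal A(M_2,a_2).$$
*The completion can be chosen to agree with $\mathrm{Kerr}(M_1,a_1)$ on a neighbourhood of $D$.*

Schwarzschild has area $16\pi M^2$ and extremal Kerr has area $8\pi M^2$. This gives the two sharp ratios in the abstract. The second is Christodoulou's maximal mass reduction of $1-1/\sqrt2\approx29\%$.

**Theorem 2.** *If $S$ is untrapped and stable, then $D$ has an $(M,a)$-completion if and only if $|S|<\mathcal A(M,a)$.*

**Corollary 3.** *Let $(M_j,a_j)$, $1\le j\le n$, with $|a_j|\le M_j$, have strictly increasing horizon areas. There are smooth asymptotically flat vacuum data on $\mathbb R^3$, containing no closed outer trapped surface, and balls $B_0\subset\dots\subset B_n$, such that:*

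- *the data are an $(M_n,a_n)$-completion of the flat ball $B_0$;*
- *the development of $B_j\setminus B_{j-1}$ contains an exact two-sided neighbourhood of a segment of the horizon of $\mathrm{Kerr}(M_j,a_j)$.*

For $n=1$ this forms every Kerr black hole. For $n=2$ it gives smooth vacuum counterexamples to the third law.

Two features of [KU2, Cz] are not claimed here. Those papers match full sphere data along a single null hypersurface, and their Cauchy surfaces lie outside the black hole. Our matching includes a spacelike step, and our Cauchy surfaces cross $\mathcal H$. We also make no claim about the past development.

### Method

Mantoulidis–Schoen [MS] and Li–Mantoulidis [LM] join horizon metrics by a path with $\lambda_1(-\Delta+\frac12R)>0$. They fix the area form by Moser's trick and traverse the path slowly, using the first eigenfunction as lapse. The resulting collar changes the horizon geometry at arbitrarily small cost in area.

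We do this along a null hypersurface. The spectral condition now keeps $\underline\theta$ negative, and small loops of metrics change the angular momentum (§3). An extremal endpoint requires a second-order computation (§4). In §5 we turn these approximate null connections into exact smooth Cauchy data.

We borrow several further ideas. Short pulses come from [Ch2], and the use of quadratic terms to change charges from [CR]. Rotating shear pulses, long damping necks, and a second-variation sign at the extremal horizon appear in [Cz]. The thin layer in §5 is a soft version of [LR], and the removal of Killing fields is in the spirit of [BCS].

## 2. Null collars

The *data* of a sphere are $x=(g,\omega,\theta,\underline\theta)$. The *boost* $L\mapsto e^fL$ changes them to $(g,\omega+df,e^f\theta,e^{-f}\underline\theta)$.

Consider a null hypersurface $I\times S^2$ with $L=\partial_v$, $\nabla_LL=\kappa L$ and trace-free shear $\sigma$. The vacuum constraint equations are [GJ]
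$$\partial_vg=\theta g+2\sigma,\tag{2.1}$$
$$\partial_v\theta=\kappa\theta-\tfrac12\theta^2-|\sigma|^2,\tag{2.2}$$
$$\partial_v\omega+\theta\omega=d\kappa+\tfrac12d\theta-\operatorname{div}\sigma,\tag{2.3}$$
$$\partial_v\underline\theta+(\kappa+\theta)\underline\theta=-Q(g,\omega).\tag{2.4}$$
The conjugate equations, along $\underline L$, are obtained by exchanging the normals and replacing $\omega$ by $-\omega$.

The *free data* are $\kappa$ and a family of metrics $\hat g(v)$ to which $g(v)$ is conformal. Normalize $\hat g$ to have constant area form and write $g=e^\varphi\hat g$. Then $\theta=\partial_v\varphi$, and $\sigma=\frac12\hat g^{-1}\partial_v\hat g$ as an endomorphism. The system is a triangular system of ODEs along the generators: first for $(\varphi,\theta)$, then for $\omega$, then for $\underline\theta$. Solutions depend continuously on the free data and endpoint values. Convergence always means $C^\infty$ convergence.

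Suppose two sets of free data have the same metric at $v=v_*$. We can *splice* them by a cutoff on an interval of length $\delta$ adjacent to $v_*$. There $\kappa$ and $\sigma$ stay bounded in every $C^k(S^2)$ as $\delta\to0$. Hence $x$ changes by $O(\delta)$ across the splice.

Define the stability operator
$$\mathcal LA=-\Delta A-2\langle\omega,dA\rangle+Q(g,\omega)A .$$
Its adjoint $\mathcal L^*$ is obtained by replacing $\omega$ by $-\omega$. For $A>0$,
$$Q(g,\omega+d\log A)=A^{-1}\mathcal LA.\tag{2.5}$$

We use the following standard facts [AMS]. The operators $\mathcal L$ and $\mathcal L^*$ have a common real, simple principal eigenvalue $\lambda$, with positive eigenfunctions. We have $\lambda>0$ if and only if some $A>0$ satisfies $\mathcal LA>0$, and likewise for $\mathcal L^*$. In that case $\mathcal L^{-1}$ exists and preserves positivity. Thus stability means $\lambda>0$.

Fix the target $(M,a)$. Let $\mathcal X$ be the space of smooth data with $\underline\theta<0$. A **collar** is a smooth solution of (2.1)–(2.4) on a compact interval, with values in $\mathcal X$. It is **Kerr-ending** if on a final subinterval it is the horizon of $\mathrm{Kerr}(M,a)$, foliated by coordinate spheres. Set
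$$\mathcal B=\text{the closure in $\mathcal X$ of the set of initial values of Kerr-ending collars.}$$
This set is invariant under diffeomorphisms of $S^2$. Sections 2–4 prove the following.

**Proposition 4.** *All untrapped stable data of area less than $\mathcal A(M,a)$ belong to $\mathcal B$.*

For any metric $g$, a partition of unity gives finitely many trace-free symmetric endomorphisms $E_j$ with $\sum_j|E_j|^2=1$. We write $ge^{2\tau E}$ for the metric $g(e^{2\tau E}\cdot,\cdot)$, which has the same area form as $g$.

**Lemma 2.1.**

1. *If $x(v)$, $0\le v\le1$, is a collar with $x(1)\in\mathcal B$, there are Kerr-ending collars converging to it on compact subsets of $[0,1)$. In particular $x(0)\in\mathcal B$.*
2. *$\mathcal B$ is invariant under boosts.*
3. *If $(g,\omega,\theta,\underline\theta)\in\mathcal B$ and $p>0$ is smooth, then $(g,\omega,\theta+p,\underline\theta)\in\mathcal B$.*
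4. *If $\lambda(g,\omega)\ge0$ and $(g,\omega,0,\underline\theta_1)\in\mathcal B$, then $(g,\omega,0,\underline\theta_0)\in\mathcal B$ for every $\underline\theta_0<0$.*

*Proof.* (1) Take Kerr-ending collars $x_n$ on $[1,T_n]$ with $x_n(1)\to x(1)$. Extend their free data smoothly to the left of $1$. On $[1-\delta_n,1]$, splice them to the free data $\kappa(v)$, $g(v)+g_n(1)-g(1)$. Solve backwards. If $\delta_n\to0$ fast enough, continuous dependence gives the convergence and keeps $\underline\theta<0$.

(2) Solve backwards on $[0,\delta]$ from the given data, with $\sigma=0$ and $\kappa=\partial_vF$, where $F=(1-v/\delta)f$. The boost of $x(v)$ by $-F$ has $v$-derivative bounded independently of $\delta$. So $x(0)$ tends to the boost of the given data by $f$. Apply (1) and closedness.

(3) Solve backwards on $[0,\delta]$ with $\kappa=0$ and $\hat g=ge^{2\tau E}$, where $\tau=(v-\delta)/\sqrt\delta$. Then $|\sigma|^2=|E|^2/\delta$. Hence $\theta$ stays bounded and $\theta(0)\to\theta(\delta)+|E|^2$, while $g,\omega,\underline\theta$ change by $O(\sqrt\delta)$. Apply this successively with $E=\sqrt p\,E_j$.

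(4) There are a constant $c>0$ and a function $A>0$ with
$$\mathcal LA=\underline\theta_0-c\,\underline\theta_1 .$$
If $\lambda>0$, take $c$ large. If $\lambda=0$, choose $c$ to make the right side orthogonal to $\ker\mathcal L^*$, and add a large multiple of the positive eigenfunction to a solution. By (2.5),
$$x(v)=\Big(g,\ \omega+d\log A,\ 0,\ A^{-1}\big[(1-v)\underline\theta_0+vc\,\underline\theta_1\big]\Big)$$
is a collar on $[0,1]$ with $\kappa=\sigma=0$. Apply (1) and (2). ∎

## 3. Changing a horizon at constant area

Let $\mathcal S=\{(g,\omega):Q(g,\omega)>0\}$. Let $\mathcal B_0\subset\mathcal S$ consist of the pairs for which $(g,\omega,0,\underline\theta)\in\mathcal B$ for some, and hence every, $\underline\theta<0$.

Call a smooth path $(g_s,\omega_s)$ **horizontal** if its area form is constant and
$$\partial_s\omega_s=-\operatorname{div}_{g_s}\sigma_s,\qquad \sigma_s=\tfrac12g_s^{-1}\partial_sg_s .\tag{3.1}$$
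Horizontal paths can be reversed, reparametrized and concatenated.

**Lemma 3.1 (slow collars).** *If a horizontal path in $\mathcal S$ has one endpoint in $\mathcal B_0$, the other endpoint is also in $\mathcal B_0$.*

*Proof.* Suppose $(g_1,\omega_1)\in\mathcal B_0$. On $[0,T]$ take $\kappa=1$ and $\hat g(v)=g_{v/T}$. Solve (2.1)–(2.3) backwards from $(g,\omega,\theta)=(g_1,\omega_1,0)$. Then
$$\theta(v)=\int_v^Te^{v-w}\Big(\tfrac12\theta(w)^2+T^{-2}|\sigma_{w/T}|^2\Big)\,dw .$$
For large $T$, a bootstrap in $C^k(S^2)$ gives $\theta=O(T^{-2})$ on $[0,T]$, for each $k$. Hence $\varphi=O(T^{-1})$. Equation (2.3) becomes
$$\partial_v(e^\varphi\omega)=-T^{-1}\operatorname{div}_{g_{v/T}}\sigma_{v/T}+O(T^{-2}),$$
so $\omega(v)=\omega_{v/T}+O(T^{-1})$. In particular $Q>0$ throughout.

Now solve (2.4) forwards from $\underline\theta(0)=-1$. Since $Q>0$, $\underline\theta$ stays negative. We obtain a collar whose final value is in $\mathcal B$, by Lemma 2.1(4). Its initial value is therefore in $\mathcal B$, and it tends to $(g_0,\omega_0,0,-1)$ as $T\to\infty$. ∎

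**Lemma 3.2 (connectedness).** *Every point of $\mathcal S$ is joined by a horizontal path in $\mathcal S$ to a pair $(g_*,0)$ with $g_*$ round.*

*Proof.* **The fibres.** The set $\mathcal S_g=\{\omega:Q(g,\omega)>0\}$ is open, and it is convex because $Q$ is concave in $\omega$. It is nonempty exactly when $\lambda_1(-\Delta_g+K)>0$. One direction follows from
$$\int\big(|df|^2+Kf^2\big)=\int\big(|df-f\omega|^2+Qf^2\big).$$
For the other, a positive first eigenfunction $w$ gives $Q(g,d\log w)=\lambda_1$.

**Motion within a fibre.** Let $E$ be trace-free and $g$-symmetric, let $\tau$ be a function, and put $g_\tau=ge^{2\tau E}$. A symmetric endomorphism $B$ satisfies
$$(\operatorname{div}_gB)_i=\frac1{\sqrt{\det g}}\partial_j\big(\sqrt{\det g}\,B^j_i\big)-\tfrac12\operatorname{tr}(Bg^{-1}\partial_ig).$$
Also $\operatorname{tr}(Eg_\tau^{-1}\partial g_\tau)=\operatorname{tr}(Eg^{-1}\partial g)+2\operatorname{tr}(E\,\partial(\tau E))$. Therefore
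$$\operatorname{div}_{g_\tau}(fE)=\operatorname{div}_g(fE)-f\big(|E|^2d\tau+\tfrac12\tau\,d|E|^2\big).\tag{3.2}$$

Take the loop $\tau=\alpha(\cos s-1)+\beta\sin s$, $0\le s\le2\pi$, where $\alpha,\beta$ are functions. By (3.1) and (3.2), its horizontal lift changes $\omega$ by exactly
$$|E|^2\int_0^{2\pi}\partial_s\tau\,d\tau\,ds=\pi|E|^2(\beta\,d\alpha-\alpha\,d\beta).$$
Running through all the $E_j$ gives $\pi(\beta\,d\alpha-\alpha\,d\beta)$. The choice $\alpha=\pm\beta\xi$ gives $\pm\pi\beta^2d\xi$.

Every one-form is $\sum f_i\,d\xi^i$, with $\xi^i$ the coordinate functions of $S^2\subset\mathbb R^3$, and each $f_i$ is a difference of two squares. So any prescribed change $\omega_1-\omega_0$ is produced by finitely many such loops.

Now let $\omega_0,\omega_1\in\mathcal S_g$. Multiply all the functions $\alpha,\beta$ by $n^{-1/2}$ and repeat the sequence of loops $n$ times. The total change is the same. The path stays within $O(n^{-1/2})$ of the segment from $(g,\omega_0)$ to $(g,\omega_1)$, so it lies in $\mathcal S$ for large $n$.

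**Motion of the metric.** We use the path of [MS] and [LM]. By uniformization, $g=e^{2f}g_{\rm round}$. Along $e^{2sf}g_{\rm round}$ the quadratic form of $-\Delta+K$ is affine in $s$, so it stays positive. Rescale to constant total area and apply Moser's trick. This gives a path from $g$ to a round metric, with constant area form and $\lambda_1>0$.

Near each parameter value this path has a horizontal lift in $\mathcal S$, because the fibre is nonempty and $\mathcal S$ is open. Choose finitely many such lifts and join them by motions within fibres. In the last fibre, move to $\omega=0$. ∎

**Lemma 3.3.** *If $\mathcal B_0$ contains a pair of area $A_*$, it contains every pair in $\mathcal S$ of smaller area.*

*Proof.* Let $\mathring g$ be the unit round metric. By Lemmas 3.1 and 3.2, it suffices to pass from $(r_2^2\mathring g,0)\in\mathcal B_0$ to $(r_1^2\mathring g,0)$ for $r_1<r_2$. The Schwarzschild cone
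$$x(r)=\big(r^2\mathring g,\ 0,\ 2/r,\ -(r-r_1)/r^2\big),\qquad r_1<r\le r_2,$$
solves (2.1)–(2.4) with $v=r$ and $\kappa=\sigma=0$. Lemma 2.1(3) gives $x(r_2)\in\mathcal B$, so every $x(r)$ is in $\mathcal B$. Boost to $\underline\theta=-1$ and let $r\downarrow r_1$. The limit is $(r_1^2\mathring g,0,0,-1)$. ∎

## 4. Kerr horizons

**Lemma 4.1.** *Let $|a|\le M$. Coordinate spheres have $\underline\theta<0$ for $r\ge r_+$ and are untrapped for $r>r_+$. They are stable for $r>r_+$ close to $r_+$.*

*Proof.* Put $\Delta_r=r^2-2Mr+a^2$ and $\Pi=(r^2+a^2)^2-\Delta_ra^2\sin^2\vartheta$. The area form is $\Pi^{1/2}\sin\vartheta\,d\vartheta\,d\phi$, and $\partial_r\Pi>0$ for $r\ge M$. The tangential parts of $\partial_t$ and $\partial_r$ are axisymmetric multiples of $\partial_\phi$, hence divergence-free. So the expansion along a normal vector $n$ is $dr(n)\,\partial_r\log\Pi^{1/2}$. Moreover
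$$-2\,dr(L)\,dr(\underline L)=|\nabla r|^2=\frac{\Delta_r}{r^2+a^2\cos^2\vartheta},$$
and on the horizon $dr(L)=0\ne dr(\underline L)$. Thus, in a smooth axisymmetric frame, $\underline\theta<0$ and $\theta=\varpi\Delta_r$ with $\varpi>0$ smooth.

Write the normal part of $\partial_r$ as $bL-A\underline L$. Near the horizon $A>0$. Equation (2.2) and the conjugate of (2.4), together with (2.5), give
$$\partial_r\theta=\mathcal L^*A-b|\sigma|^2+O(\Delta_r).$$
Since $\sigma=0$ on the horizon, $|\sigma|^2=O((r-r_+)^2)=O(\Delta_r)$. Hence
$$\mathcal L^*A=2(r-M)\varpi+O(\Delta_r).$$
As $r\downarrow r_+$ we have $\Delta_r/(r-M)\to0$, also when $|a|=M$. So $\mathcal L^*A>0$. ∎

On the horizon take $L$ to be the Killing generator. The data are then independent of $v$, and (2.4) gives $Q=-\kappa\underline\theta$, where $\kappa$ is the surface gravity. If $|a|<M$, the horizon therefore supplies a pair in $\mathcal B_0$ of area $\mathcal A(M,a)$. If $|a|=M$, then $Q=0$ and we need the next lemma.

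**Lemma 4.2.** *If $|a|=M$, then $\mathcal B_0$ contains pairs of area arbitrarily close to $\mathcal A(M,a)$.*

*Proof.* **Background.** Scale so that $2M^2=1$, take $a=M$, and put $z=\cos\vartheta$ and $y=-\phi$. The horizon data are
$$g_0=\frac{dz^2}P+P\,dy^2,\qquad \omega_0=\frac{z\,dz+P\,dy}{\psi},\qquad \psi=1+z^2,\qquad P=\frac{2(1-z^2)}{\psi}.$$
To obtain $\omega_0$, use $\omega(X)=\frac12dL^\flat(\underline L,X)$ for the Killing generator. Here $L^\flat=\frac12\psi\,dr+(r-M)\alpha+O((r-M)^2)$, where $\alpha$ restricts to $P\,d\phi$ on the spheres.

We have $Q(g_0,\omega_0)=0$, so $\lambda=0$, and
$$Z:=\nabla\psi-2\psi\omega_0^\sharp=-2\partial_y .$$
Consequently $\int\psi\,\mathcal L_0f=\int Z(f)=0$ for all $f$. Thus the kernel of $\mathcal L_0$ consists of the constants, and its range is $\psi^\perp$. All integrals over the sphere use $dz\,dy$.

**The perturbation.** Choose nonzero functions $b\in C_c^\infty(0,1)$ and $c\in C_c^\infty(-1,1)$, and a large integer $m$. Set
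$$h=b(v)\,c(z)\cos\big(m(y+\log v)\big),\qquad \hat P=Pe^{2\varepsilon h}.$$
On $[0,1]$ take the free data
$$\hat g=\frac{dz^2}{\hat P}+\hat P\,dy^2,\qquad\kappa=\partial_vF,\qquad F=\varepsilon(2h+G)+\varepsilon^2F_2 .$$
The functions $G,F_2$ are chosen below and vanish near $v=1$. Solve (2.1)–(2.3) backwards from $(g_0,\omega_0,0)$.

Here $\sigma=\varepsilon h_vE$ with $E=\operatorname{diag}(-1,1)$, and
$$\operatorname{div}_{g_0}(fE)=-(f_z+fP'/P)\,dz+f_y\,dy .$$
Using (3.2), we find, for fixed $m$,
$$\varphi=\varepsilon^2\varphi_2+O(\varepsilon^3),\qquad \omega=\omega_0+\varepsilon\eta+\varepsilon^2(\omega_2+dF_2)+O(\varepsilon^3),$$
where
$$\varphi_2(v)=-2\int_v^1(s-v)\,h_v(s)^2\,ds,$$
$$\eta=(3h_z+hP'/P)\,dz+h_y\,dy+dG,$$
$$\omega_2(v)=-2\int_v^1(h_v\,dh)(s)\,ds-\varphi_2\omega_0+\tfrac12d\varphi_2 .$$
We expand $Q(g,\omega)=e^{-\varphi}\big(Q(\hat g,\omega)-\frac12\Delta_{\hat g}\varphi\big)$ using
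$$Q(\hat g,\omega)=-\tfrac12\partial_z^2\hat P-\tfrac12\partial_y^2\hat P^{-1}-\partial_z(\hat P\omega_z)-\partial_y(\omega_y/\hat P)-\hat P\omega_z^2-\omega_y^2/\hat P.\tag{4.1}$$
Here $\omega_z,\omega_y$ denote the components of $\omega$.

**First order.** The coefficient of $\varepsilon$ has the form $\mathcal L_0G+R_1$. The terms of $R_1$ containing $y$-derivatives are
$$P^{-1}\big(h_{yy}-h_{yy}+2\omega_{0,y}h_y-2\omega_{0,y}h_y\big)=0 .$$
So $R_1$ is bounded independently of $m$, and it has only the Fourier modes $\pm m$ in $y$. Let $G$ be the solution of $\mathcal L_0G=-R_1$ in those modes. We have
$$\int G\mathcal L_0G=\int\big(|dG|^2+G^2\operatorname{div}\omega_0\big),\qquad \int|dG|^2\ge\frac{m^2}2\int G^2 .$$
Hence $\|dG\|_{L^2}=O(1/m)$.

**Second order.** The coefficient of $\varepsilon^2$ is $\mathcal L_0F_2+R_2$, where $R_2$ does not depend on $F_2$ and vanishes near $v=1$. Put $q(v)=\int\psi R_2\big/\int\psi$. Let $F_2$ be the mean-zero solution of $\mathcal L_0F_2=q-R_2$. Then
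$$Q(g,\omega)=\varepsilon^2q(v)+O(\varepsilon^3).\tag{4.2}$$

To compute $q$, multiply (4.1) by $\psi$ and integrate by parts. The terms linear in $\omega_2$ give $\omega_2(Z)$. The terms quadratic in $\eta$ give $-\psi|\eta|^2$. The remaining terms are bounded multiples of $h\eta$ or $h^2$. Including the conformal factor, we obtain
$$\int\psi R_2=\int\Big(-\frac\psi Ph_y^2+4\int_v^1h_vh_y\,ds+W\varphi_2\Big)+O(m),$$
where
$$W=\frac{2P}{\psi}-\tfrac12\Delta\psi=\frac{2P}\psi-(zP)' .$$
Integrate in $v$ and use $vh_v=h_y+O(1)$:
$$\Big(\int\psi\Big)\int_0^1q\,dv=\iint\Big(-\frac\psi Ph_y^2+4vh_vh_y-Wv^2h_v^2\Big)+O(m)=\iint\Big(4-\frac\psi P-W\Big)h_y^2+O(m).$$
At $z=0$ the last coefficient is $4-\frac12-2=\frac32$, and $\iint h_y^2$ is a positive multiple of $m^2$. Take $c$ supported near $0$ and then fix $m$ large. We get $\int_0^1q>0$.

**Conclusion.** Let $I(v)=\int_v^1q$. Choose a regular value of $I$ in $(0,I(0))$, and let $v_0$ be its largest preimage. Then $q(v_0)>0$ and $\int_{v_0}^vq>0$ for $v\in(v_0,1]$. Hence $\int_{v_0}^vq\ge c_0(v-v_0)$ for some $c_0>0$.

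Solve (2.4) with $\underline\theta(v_0)=0$. By (4.2),
$$\partial_v\big(e^{F+\varphi}\underline\theta\big)=-\varepsilon^2q+O(\varepsilon^3).$$
For small $\varepsilon$, therefore, $\underline\theta<0$ on $(v_0,1]$, and $Q>0$ at $v_0$.

Lemma 2.1(4), with $\lambda=0$, gives $x(1)\in\mathcal B$. So $x(v)\in\mathcal B$ for all $v>v_0$. Boost $x(v)$ by the constant factor $v-v_0$ and let $v\downarrow v_0$. The limit is $(g(v_0),\omega(v_0),0,-Q|_{v_0})$. Thus $(g(v_0),\omega(v_0))\in\mathcal B_0$, and its area is $\mathcal A(M,a)+O(\varepsilon^2)$. ∎

**Proof of Proposition 4.** By Lemma 3.3 and this section, $\mathcal B_0$ contains every pair in $\mathcal S$ of area less than $\mathcal A(M,a)$. Boost the given data so that $Q>0$. Then $(g,\omega,0,\underline\theta)\in\mathcal B$. Apply Lemma 2.1(3) with $p=\theta$, and undo the boost. ∎

## 5. From collars to Cauchy data

We use two standard tools.

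**(T1) The characteristic initial value problem** [R, L]. Prescribe smooth solutions of (2.1)–(2.4) and of the conjugate equations on two null hypersurfaces issuing from a common sphere, both to the future or both to the past. Assume that their data on that sphere agree up to a boost. Then there is a unique smooth vacuum solution in double null gauge on a one-sided neighbourhood of their union.

Rendall's method reduces this to an ordinary Cauchy problem, so Cauchy stability applies in the following form. If a solution exists near a compact domain of dependence, then so do the solutions with nearby data. They depend only on the data near that domain, continuously in $C^\infty$, and smoothly on parameters.

**(T2) Local deformation of the constraints** [CS, §§4–5; CD; CH, §§5–6]. Let $\Phi$ be the constraint map and let $(\gamma,k)$ be smooth vacuum data. A *KID* is a solution $(N,Y)$ of
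$$\pounds_Y\gamma+2Nk=0,\qquad \pounds_Yk+\nabla^2N=N\big(\operatorname{Ric}+(\operatorname{tr}k)k-2k^2\big).\tag{5.1}$$
Let $V$ be a precompact connected smooth domain with KID space $\mathcal K$, and let $\zeta\in C_c^\infty(V)$ be a nonzero bump function.

Suppose $(\gamma',k')$ is smooth and close to $(\gamma,k)$, with $\Phi(\gamma',k')$ supported in a fixed compact subset of $V$. Then there is a smooth correction $(\dot\gamma,\dot k)$, vanishing outside $V$, with
$$\Phi(\gamma'+\dot\gamma,k'+\dot k)\in\zeta\mathcal K,\qquad \|(\dot\gamma,\dot k)\|_{C^{2,\alpha}}\le C\|\Phi(\gamma',k')\|_{C^{0,\alpha}\times C^{1,\alpha}} .$$
Here $0<\alpha<1$. The correction tends to zero in $C^\infty$ as $(\gamma',k')\to(\gamma,k)$.

Equations (5.1) express the second derivatives of a KID linearly in its one-jet, with coefficients involving two derivatives of $\gamma$ and one of $k$. So on a connected domain $\dim\mathcal K\le10$, and a nonzero KID cannot vanish on an open set.

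Now assume that $S$ is untrapped and stable, with $|S|<\mathcal A(M,a)$. We construct a completion in five steps.

### Step 1. Removing the KIDs

Foliate a thin annulus outside $S$ by spheres with the same three properties. Among the subannuli bounded by leaves, choose one whose KID space has maximal dimension. Every KID on a smaller such subannulus then extends to it.

Shrink it further. The null hypersurfaces issuing from its leaves give a double null region
$$\mathcal R=[0,1]_u\times[0,1]_v\times S^2$$
in the development, in which all spheres $S_{u,v}$ are untrapped. The annulus is $\{u+v=1\}$, with $v$ increasing outward. Let $U$ be the part $\frac14<v<\frac12$ of the annulus, and $U_0$ the part $\frac14<v<\frac13$.

**Lemma 5.1.** *There are arbitrarily $C^\infty$-small vacuum perturbations of the data near this annulus which vanish for $v\le\frac13$ and have no nonzero KID on $U$.*

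*Proof.* Choose finitely many points $p_i\in U\setminus\overline{U_0}$ such that no nonzero KID vanishes at all of them. Let $\Theta\ne0$ be a compactly supported, trace-free, divergence-free symmetric tensor on $\mathbb R^3$ whose moments of orders $0$ and $1$ vanish. For example, take $\partial_1^2$ of a nonzero compactly supported linearized Cotton–York tensor.

In normal coordinates $\xi$ at each $p_i$, add $\varepsilon\rho\,\Theta(\xi/\rho)$ to $k$. Here $\rho$ is small, and $\varepsilon$ is small depending on $\rho$. Since $\gamma_{ab}-\delta_{ab}=O(|\xi|^2)$, the constraint error is $O(\varepsilon)$ in $C^{0,\alpha}\times C^{1,\alpha}$, uniformly in $\rho$.

Apply (T2) on an annulus that starts at $v=\frac13$ and extends beyond $v=1$. Take $\zeta$ supported beyond $v=1$, and discard that outer part. We obtain vacuum data, with a correction that is $O(\varepsilon)$ in $C^{2,\alpha}$, uniformly in $\rho$.

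Suppose these data have a nonzero KID $X$ on $U$. On $U_0$ it agrees with a nonzero KID $(N,Y)$ of the original data, which we normalize to have norm one. The linear ODE systems for the two one-jets have coefficients differing by $O(\varepsilon)$. Hence $X=(N,Y)+\varepsilon(\dot N,\dot Y)$, with $(\dot N,\dot Y)$ bounded in $C^2$.

Subtract the two versions of (5.1) and divide by $\varepsilon$. Near $p_i$ this gives
$$\partial_a\dot Y_b+\partial_b\dot Y_a+2\rho N\,\Theta_{ab}(\xi/\rho)=f_{ab},$$
$$\partial_a\partial_b\dot N+Y^c(\partial_c\Theta_{ab})(\xi/\rho)=f'_{ab},$$
where $f$ is bounded in $C^{1,\alpha}$ and $f'$ in $C^{0,\alpha}$, uniformly in $\rho$.

Integrate the first equation against $\rho^{-3}\Theta(\xi/\rho)$ and the second against $\rho^{-3}Y^c(p_i)(\partial_c\Theta)(\xi/\rho)$. The displayed terms in $\dot Y$ and $\dot N$ drop out because $\Theta$ is divergence-free. The vanishing moments then give
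$$N(p_i)\int|\Theta|^2=O(\rho^\alpha),\qquad\int|Y^c(p_i)\partial_c\Theta|^2=O(\rho^\alpha).$$
The last integral is a positive definite quadratic form in $Y(p_i)$, since $\Theta$ has compact support. So $(N,Y)(p_i)\to0$ for every $i$ as $\rho\to0$. This contradicts the choice of the points $p_i$. ∎

Fix such a perturbation. By Cauchy stability, $\mathcal R$ and the properties of the spheres persist. We keep the same notation.

### Step 2. A spacetime around the collar

Proposition 4 applies to $S_{0,1}$. By Lemma 2.1(1), there are Kerr-ending collars $x_n$ on $[0,T_n]$ that converge, for $v\le\frac78$, to the collar $\{u=0\}\subset\mathcal R$.

We may assume that $x_n$ is induced on a null hypersurface $H_n$ with a two-sided vacuum neighbourhood $\mathcal N_n$, equal to Kerr near the final segment.

To arrange this, fix $n$. Move the final segment to a nearby outgoing null hypersurface just inside the Kerr horizon. Extend its free data to $[0,T_n]$, keeping them close to those of $x_n$, and solve the constraints backwards. Then solve the characteristic problem to the past, with Kerr data on the ingoing hypersurface through the last sphere.

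By (T1), the solution exists on a slab whose width stays bounded below as the displacement tends to zero. By uniqueness it is Kerr over the final segment. The Kerr horizon continues backwards inside this slab and carries a Kerr-ending collar as close to $x_n$ as we wish. We replace $x_n$ by that collar.

### Step 3. A thin layer

The transversal derivatives of the metric along $H_n$ are not controlled. We remove their effect in a thin layer on the inner side of $H_n$.

Fix $n$. Parametrize the ingoing null hypersurface through the first sphere of $H_n$ by $u$, so that at the corner $u=0$ and $\Omega^2:=-\mathbf g(\partial_u,\partial_v)$ has the same value as in $\mathcal R$. On $0\le u\le\delta$, splice its free data to those of $\{v=0\}\subset\mathcal R$, with the latter metrics shifted by $g_n(0)-g(0,0)$. Use a cutoff $\chi(u/\delta)$ that leaves the data unchanged for $u\le\delta/3$.

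**Lemma 5.2.** *For small $\delta$, the solution with these data and the data on $H_n$ exists for $0\le u\le\delta$, $0\le v\le\frac45$. As $\delta\to0$, the quantities $g(u,\cdot)$ and $\Omega(u,\cdot)$ converge smoothly in $v$ and the angles to their values at $u=0$, uniformly for $u\in[0,\delta]$.*

*Proof.* Let $z$ denote angular coordinates, transported first along $\{v=0\}$ and then along the outgoing generators. Put $\mu=\sqrt\delta$. Around a point $z_0$, set
$$u=\mu^2u',\qquad z=z_0+\mu y,$$
and multiply the spacetime metric by $\mu^{-2}$.

The outgoing data become $g_{AB}(v,z_0+\mu y)\,dy^Ady^B$ and $\kappa(v,z_0+\mu y)$. The ingoing free metric is a combination, with weights $\chi(u')$ and $1-\chi(u')$, of two smooth families evaluated at $(\mu^2u',z_0+\mu y)$. These families agree at $u=0$. The ingoing expansion and the ingoing $\kappa$ acquire a factor $\mu^2$, and the components of $\omega$ acquire a factor $\mu$. The value of $\Omega$ is unchanged.

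Thus the rescaled data are smooth in the parameters $(\mu,z_0)$ up to $\mu=0$. At $\mu=0$ they are the data of the plane wave
$$-2\Omega^2(v,z_0)\,du'dv+g_{AB}(v,z_0)\,dy^Ady^B,\qquad\partial_v\log\Omega^2=\kappa .$$
This metric is vacuum by (2.2), and it exists for all $u'$.

By (T1), for small $\mu$ the rescaled solutions exist near $\{0\le u'\le1,\ 0\le v\le\frac45,\ y=0\}$ and depend smoothly on $(\mu,z_0)$. By uniqueness they patch together over $S^2$. Their components $g_{AB},\Omega$ at $y=0$ are the original components at $(\mu^2u',v,z_0)$. These are therefore smooth in $(\mu,u',v,z_0)$, and at $\mu=0$ they do not depend on $u'$. ∎

The sphere data on $\{v=0\}$ change by $O(\delta)$ across the splice. Choose $\delta=\delta_n\to0$ fast enough. Then the characteristic data on $\{u=\delta_n\}\cup\{v=0,\ u\ge\delta_n\}$ converge to those of $\mathcal R$.

By (T1), for large $n$ we obtain smooth vacuum metrics $\mathbf g_n$ on $[0,\frac78]\times[0,\frac34]\times S^2$ that converge to the metric of $\mathcal R$ on $u\ge\delta_n$. By uniqueness, $\mathbf g_n$ agrees with the metric of $\mathcal N_n$ near $u=0$.

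All the spheres $S_{u,v}$ are untrapped for $\mathbf g_n$. Outside the layer this follows from the convergence. Inside it, $\theta>0$ by Lemma 5.2, and $\underline\theta<0$ is preserved in $u$ by the conjugate of (2.2).

### Step 4. The Cauchy surface

Near $\overline U$, the Cauchy data induced by $\mathbf g_n$ converge to those of Step 1. Interpolate with a fixed cutoff in $U$, keeping the old data on the inner side and the new data on the outer side. There are no KIDs on $U$, so for large $n$ (T2) corrects the interpolation to exact vacuum data. The leaves remain untrapped. Fix such an $n$.

This extends $D$ out to the sphere $S_{3/8,5/8}$ of $\mathbf g_n$. We continue with three families of untrapped spheres. Each has normal velocity in the convex cone
$$\{c_1L-c_2\underline L:\ c_1,c_2>0\},\tag{5.2}$$
so it sweeps out a spacelike hypersurface.

*First piece.* Take the spheres $S_{u,v}$ along the segment from $(\frac38,\frac58)$ to $(0,\frac23)$. The last of them lies on $H_n$.

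*Second piece.* Choose $T'$ in the interior of the final Kerr segment, and let $t=t_0$ on the horizon sphere $v=T'$. On the coordinate spheres $\{t=t_0,r\}$ choose outgoing null normals $L_r$, smooth in $r$ and equal to $\partial_v$ at $r_+$. Let $\ell(v,p)\le0$ be the affine parameter of the point $(v,p)\in H_n$, measured from $v=T'$. Define
$$\Psi(r,v,p)=\exp\big(\ell(v,p)L_r(p)\big).$$

For $r>r_+$ close to $r_+$, the spheres $\Psi(r,v,S^2)$ have $\underline\theta<0$ by continuity. They have $\theta>0$ by Lemma 4.1 and (2.2), since the affine expansion is nondecreasing towards the past.

The product of $\partial_r\Psi$ with the affine tangent is constant along each null geodesic, and it is positive at $v=T'$. Hence, for small $\epsilon>0$, the family
$$r=r_++\epsilon(v-\tfrac23),\qquad\tfrac23\le v\le T',$$
has normal velocity in (5.2).

*Third piece.* From the last sphere of the second piece, follow the coordinate spheres of $\{t=t_0\}$ to infinity.

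It remains to round the corners. Near a corner sphere, write the leaves as normal graphs over it and smooth in the leaf parameter. The velocity stays in (5.2) by convexity. The leaves stay $C^2$-close to the corner sphere, so they remain untrapped. We obtain smooth vacuum data $\Sigma$ satisfying (a).

### Step 5. The development

Attach a neighbourhood of the Kerr region $\{t\ge t_0,\ r\ge r_+\}$ to $\mathcal N_n$. Let $\mathcal H$ be $H_n$ continued by the Kerr horizon. The region outside $\mathcal H$ and to the future of $\Sigma$ consists of this Kerr region and the compact wedge between $H_n$ and the second piece.

A past-directed causal curve cannot cross $\mathcal H$ from the outer side to the inner side. In the Kerr region $t$ is a time function and the radial speed is bounded, so a past-inextendible causal curve reaches $t=t_0$. There it either meets $\Sigma$ or enters the wedge. The wedge is compact and carries a time function, so the curve leaves it, necessarily through $\Sigma$.

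The same holds for points just inside $\mathcal H$, because their past is confined by a nearby outgoing null hypersurface. Thus a neighbourhood of the whole region lies in the domain of dependence of $\Sigma$, and it embeds in the maximal development. This proves (b).

Finally, $\Sigma$ crosses $\mathcal H$ transversally near $S_{0,2/3}$, in a sphere that lies outside $D$ and encloses $S$. This proves (c).

## 6. Proofs of the main results

**Necessity in Theorems 1 and 2.** By (a), the leaves outside $S$ have positive mean curvature in $\Sigma$. The divergence theorem, applied to their unit normal between $S$ and $S_*$, gives $|S|<|S_*|$. The expansion of $\mathcal H$ vanishes in the Kerr region, so by (2.2) it is nonnegative earlier. Therefore
$$|S|<|S_*|\le\mathcal A(M,a).$$

**Sufficiency in Theorem 2.** This is §5.

**Sufficiency in Theorem 1.** Enlarge $D$ within its Kerr slice to a coordinate sphere just outside the horizon. By Lemma 4.1 this sphere is untrapped and stable, and the intervening spheres are untrapped. Its area is less than $\mathcal A(M_2,a_2)$ if it is close enough to the horizon. Apply Theorem 2. ∎

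**Proof of Corollary 3.** Take a flat ball $B_0$ with $k=0$ and boundary area less than $\mathcal A(M_1,a_1)$. Its boundary is untrapped and stable, so §5 gives an $(M_1,a_1)$-completion.

In Step 4, $\epsilon$ can be arbitrarily small. Hence we can arrange that one leaf is a Kerr coordinate sphere as close to the horizon as we wish. By Lemma 4.1 it is untrapped and stable, and if $n\ge2$ we can make its area less than $\mathcal A(M_2,a_2)$. Let $B_1$ be the ball it bounds.

By Step 5, the development of $B_1\setminus B_0$ contains a neighbourhood of the Kerr horizon segment preceding $v=T'$. Changing the data outside $B_1$ does not affect this neighbourhood. Repeat the construction with $D=B_1$, and continue inductively.

The final data are foliated, away from the origin, by untrapped spheres. Any closed embedded surface touches an outermost leaf from inside. At the point of contact its outward expansion is at least that of the leaf, which is positive. So no such surface is outer trapped. ∎

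## References

[ACR] S. Aretakis, S. Czimek, I. Rodnianski, *The characteristic gluing problem for the Einstein equations and applications*, arXiv:2107.02441.

[AMS] L. Andersson, M. Mars, W. Simon, *Stability of marginally outer trapped surfaces and existence of marginally outer trapped tubes*, Adv. Theor. Math. Phys. 12 (2008).

[BCS] R. Beig, P. T. Chruściel, R. Schoen, *KIDs are non-generic*, Ann. Henri Poincaré 6 (2005).

[CD] P. T. Chruściel, E. Delay, *On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications*, Mém. Soc. Math. Fr. 94 (2003).

[CGRS] J. Crump, M. Gadioux, H. Reall, J. Santos, *Violation of the third law of black hole mechanics in vacuum gravity*, arXiv:2601.20955.

[CH] J. Corvino, L.-H. Huang, *Localized deformation for initial data sets with the dominant energy condition*, Calc. Var. PDE 59 (2020).

[Ch1] D. Christodoulou, *Reversible and irreversible transformations in black-hole physics*, Phys. Rev. Lett. 25 (1970).

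[Ch2] D. Christodoulou, *The Formation of Black Holes in General Relativity*, EMS, 2009.

[CR] S. Czimek, I. Rodnianski, *Obstruction-free gluing for the Einstein equations*, arXiv:2210.09663.

[CS] J. Corvino, R. Schoen, *On the asymptotics for the vacuum Einstein constraint equations*, J. Differential Geom. 73 (2006).

[Cz] S. Czimek, *Characteristic gluing to extremal Kerr horizons and the third law of black hole thermodynamics in vacuum*, arXiv:2610.35836.

[GJ] E. Gourgoulhon, J. L. Jaramillo, *A 3+1 perspective on null hypersurfaces and isolated horizons*, Phys. Rep. 423 (2006).

[H] S. W. Hawking, *Gravitational radiation from colliding black holes*, Phys. Rev. Lett. 26 (1971).

[KU1] C. Kehle, R. Unger, *Gravitational collapse to extremal black holes and the third law of black hole thermodynamics*, J. Eur. Math. Soc., doi:10.4171/JEMS/1591.

[KU2] C. Kehle, R. Unger, *Event horizon gluing and black hole formation in vacuum: the very slowly rotating case*, arXiv:2304.08455.

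[L] J. Luk, *On the local existence for the characteristic initial value problem in general relativity*, Int. Math. Res. Not. (2012).

[LM] C. Li, C. Mantoulidis, *Metrics with $\lambda_1(-\Delta+kR)\ge0$ and flexibility in the Riemannian Penrose inequality*, Comm. Math. Phys. 401 (2023).

[LMe] J. Li, H. Mei, *A construction of collapsing spacetimes in vacuum*, Comm. Math. Phys. 378 (2020).

[LR] J. Luk, I. Rodnianski, *Local propagation of impulsive gravitational waves*, Comm. Pure Appl. Math. 68 (2015).

[MS] C. Mantoulidis, R. Schoen, *On the Bartnik mass of apparent horizons*, Class. Quantum Grav. 32 (2015).

[R] A. D. Rendall, *Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations*, Proc. Roy. Soc. London A 427 (1990).
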